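# Centro-affine function-valued valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge3$ we classify all $\mathrm{SL}(n)$ contravariant valuations with values in $C(\mathbb R^n\setminus\{o\})$ on polytopes containing the origin in their *interiors*. No continuity, measurability or homogeneity in the polytope is assumed. The measurable valuations form three explicit families and are automatically continuous. Along the way we classify all real-valued $\mathrm{SL}(n)$ invariant valuations on these polytopes, which solves a problem stated by Ludwig. The answer involves Milnor K-theory.

## 1. Introduction

Let $\mathcal P^n_o$ and $\mathcal K^n_o$ be the convex polytopes and convex bodies in $\mathbb R^n$ that contain the origin $o$. Let $\mathcal P^n_{(o)}$ and $\mathcal K^n_{(o)}$ be those that contain it in their interiors. A map $Z$ is a *valuation* if $Z(P\cup Q)+Z(P\cap Q)=ZP+ZQ$ whenever all four sets lie in its domain. A map with values in $\mathcal C=C(\mathbb R^n\setminus\{o\})$ is *contravariant* if $Z(\phi P)(\phi x)=ZP(x)$ for all $\phi\in\mathrm{SL}(n)$.

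We write $V$ for volume, $[\,\cdot\,]$ for convex hull, $K^*$ for the polar body and $\|\cdot\|_K$ for the gauge. For a facet $F$ in the hyperplane $\{y:u_F\cdot y=1\}$, put $t_F=u_F\cdot x$ and $V_F=V([o,F])$.

### Known results

For $n\ge3$, Li [10] classified the contravariant $C(\mathbb R^n)$-valued valuations that are continuous on $\mathcal K_o^n$ or measurable on $\mathcal P^n_o$. The covariant case is treated in [11]. The strongest contravariant result is due to Tang, Li and Leng [18], who allowed values in $\mathcal C$ and removed measurability. On $\mathcal P^n_{(o)}$ their valuations have the form $c+\sum_F\zeta(t_F,V_F)$.

These proofs use simplices with a vertex at $o$, so $Z$ must be defined on all of $\mathcal P_o^n$. This excludes operators as basic as $P\mapsto\|\cdot\|_P$. On $\mathcal P^n_{(o)}$ and $\mathcal K^n_{(o)}$, to my knowledge, only special cases have been classified:

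- homogeneous valuations with values in $\mathbb R$, star bodies or convex bodies, by Ludwig [12, 13, 14] and Haberl and Ludwig [5];
- measurable valuations with values in $\mathbb R$, vectors or symmetric tensors, by Haberl and Parapatits [6, 7, 8].

Without measurability, even the real-valued case is stated as an open problem in [15, §2.1].

### New results

We need two kinds of valuations.

First, let $\mathcal G$ be the space of continuous $g:\mathbb R\to\mathbb R$ that are $C^1$ on $\mathbb R^\times=\mathbb R\setminus\{0\}$. Put
$$M_gK(x)=\int_{K^*}g''(x\cdot y)\,dy,$$
where $g''$ is a distribution (see §5.1). Examples are the $L_p$ moment functions of $K^*$, its Laplace transform and, for $g=|t|/2$, the radial function of its intersection body.

Second, let $\mathsf K_m=K^M_m(\mathbb R)\otimes\mathbb Q$. This is the $\mathbb Q$-vector space generated by symbols $\{a_1,\dots,a_m\}$, $a_i\in\mathbb R^\times$, which are homomorphisms in each entry and vanish when $a_i+a_{i+1}=1$. Put
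$$\langle a_0,\dots,a_m\rangle=\{a_0/a_1,\dots,a_0/a_m\}.$$
Call an additive map $\ell:\mathsf K_m\to\mathbb R$ *differential* if $a_1\cdots a_m\,\ell\{a_1,\dots,a_m\}$ is a derivation in each variable. Equivalently, $\ell=\Lambda\circ d\log$ for an $\mathbb R$-linear form $\Lambda$ on the Kähler differentials $\Omega^m_{\mathbb R/\mathbb Q}$.

For a simplex $S=[v_0,\dots,v_n]$, let $p_0,\dots,p_n$ be the barycentric coordinates of $o$. Let $\varepsilon=\operatorname{sgn}\det(v_1-v_0,\dots,v_n-v_0)$, and let $t_i=t_F$ for the facet $F$ opposite $v_i$. We show that
$$\kappa(S)=\varepsilon\langle p_0,\dots,p_n\rangle,\qquad L_\ell S(x)=\varepsilon\sum_{i=0}^n(-1)^i\,t_i\;\ell\langle p_j\rangle_{j\ne i}\tag{1}$$
extend uniquely to valuations on $\mathcal P^n_{(o)}$, for every differential $\ell$ on $\mathsf K_{n-1}$.

**Theorem A.** *Let $n\ge3$. A map $Z:\mathcal P^n_{(o)}\to\mathcal C$ is a contravariant valuation if and only if*
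$$\begin{aligned}ZP(x)={}&\sum_F\zeta(t_F,V_F)+\eta(\|x\|_P)+\eta(-\|{-x}\|_P)+M_gP(x)\\&+\psi(V(P^*))+\Theta(\kappa(P))+L_\ell P(x).\end{aligned}\tag{2}$$
*Here $\zeta:\mathbb R^2\to\mathbb R$ is continuous in the first variable and additive in the second, $\eta\in C(\mathbb R^\times)$ and $g\in\mathcal G$. The maps $\psi:\mathbb R\to\mathbb R$ and $\Theta:\mathsf K_n\to\mathbb R$ are additive, and $\ell$ is differential.*

Call $Z$ *measurable* if $P\mapsto ZP(x)$ is Borel for every $x$. Let $h_K$ be the support function and $V_K$ the cone-volume measure of $K$.

**Theorem B.** *Let $n\ge3$. The measurable contravariant valuations $\mathcal P^n_{(o)}\to\mathcal C$, and likewise the continuous contravariant valuations $\mathcal K^n_{(o)}\to\mathcal C$, are exactly the maps*
$$ZK(x)=\int_{S^{n-1}}\zeta\Big(\frac{x\cdot u}{h_K(u)}\Big)dV_K(u)+\eta(\|x\|_K)+\eta(-\|{-x}\|_K)+M_gK(x)\tag{3}$$
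*with $\zeta\in C(\mathbb R)$, $\eta\in C(\mathbb R^\times)$ and $g\in\mathcal G$. These functions are unique up to a linear function, a multiple of $\operatorname{sgn}$, and an affine function, respectively.*

**Theorem C.** *Let $n\ge2$. A map $\mu:\mathcal P^n_{(o)}\to\mathbb R$ is an $\mathrm{SL}(n)$ invariant valuation if and only if*
$$\mu(P)=c+\psi_1(V(P))+\psi_2(V(P^*))+\Theta(\kappa(P))$$
*with $c\in\mathbb R$ and additive maps $\psi_1,\psi_2,\Theta$.*

The K-theoretic terms do occur, because a symbol with algebraically independent entries has nonzero $d\log$. In §6 we recover Li's main theorem from Theorem B and classify contravariant Minkowski valuations without homogeneity.

**Method.** We decompose $P$ into signed pyramids with apex at the evaluation point $x$. This reduces Theorem A to Theorem C in dimension $n-1$, together with regularity questions for functions of one variable.

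The use of double pyramids in §4 comes from [12, 6]. Formula (4) is a form of Filliman's duality [3]. The symbol $\kappa(S)$ is modelled on Suslin's cocycle [17] and on the canonical form of a simplex [1]. No earlier classification of valuations is used.

## 2. Extension and reduction to simplices

Call an $n$-dimensional polytope *admissible* if none of its facet hyperplanes contains $o$. Let $A_n$ be the group generated by the indicator functions of admissible polytopes, modulo equality almost everywhere. We identify sets with their indicator functions. Thus $A_n$ contains every bounded set whose boundary lies in finitely many hyperplanes that miss $o$.

**Lemma 1.** *Every valuation $\mu$ on $\mathcal P^n_{(o)}$ with values in an abelian group extends uniquely to a homomorphism on $A_n$.*

*Proof.* Put $H_u=\{y:u\cdot y\le1\}$. An admissible polytope equals $P\setminus\bigcup_jH_{u_j}$ almost everywhere, for some $P\in\mathcal P^n_{(o)}$. By inclusion–exclusion, $\mathcal P^n_{(o)}$ generates $A_n$. This gives uniqueness.

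For $P\in\mathcal P^n_{(o)}$ define
$$d(P;u_1,\dots,u_k)=\sum_{J\subset\{1,\dots,k\}}(-1)^{|J|}\mu\Big(P\cap\bigcap_{j\in J}H_{u_j}\Big).$$
We claim that this vanishes if $P\subset\bigcup_j H_{u_j}$. For $k=1$ this is trivial, and for $k=2$ it is the valuation property.

Let $k\ge3$. By the minimax theorem, $P\subset H_u$ for some convex combination $u$ of the $u_j$. Hence there is $w\in[u_1,u_2]$ with $P\subset H_w\cup H_{u_3}\cup\dots\cup H_{u_k}$. Also $H_w\subset H_{u_1}\cup H_{u_2}$. Now
$$d(P;u_1,\dots,u_k)=d(P;w,u_1,\dots,u_k)+d(P\cap H_w;u_1,\dots,u_k).$$
The first term is a signed sum of terms $d(P';w,u_3,\dots,u_k)$ with $P'\subset P$. The second is a signed sum of terms $d(P';u_1,u_2)$ with $P'\subset H_w$. All of these vanish by induction, which proves the claim.

Now suppose $\sum m_iP_i=0$ in $A_n$, with $P_i\in\mathcal P^n_{(o)}$. Let $U_i$ be the set of vectors $u_F$ of $P_i$, let $U=\bigcup U_i$, and let $Q$ be a polytope containing all $P_i$. For $W\subset U$ put
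$$Q_W=Q\cap\bigcap_{u\in W}H_u,\qquad C_W=Q_W\setminus\bigcup_{u\in U\setminus W}H_u,\qquad d_W=d(Q_W;U\setminus W).$$
Möbius inversion gives $\mu(P_i)=\sum_{W\supset U_i}d_W$. If $C_W$ is empty, then $d_W=0$ by the claim. Otherwise $C_W$ has interior points. The coefficient of $d_W$ in $\sum m_i\mu(P_i)$ is then the value of $\sum m_iP_i$ on $C_W$, which is $0$. Hence $\sum m_i\mu(P_i)=0$. ∎

By uniqueness, the extension inherits invariance or contravariance. Let $\chi$ and $V^*$ denote the extensions of $P\mapsto1$ and $P\mapsto V(P^*)$. Thus $\chi(f)$ is the value of $f$ near $o$.

**Lemma 2.** *The simplices in $\mathcal P^n_{(o)}$ generate $A_n$. For every admissible simplex,*
$$V^*(S)=\frac1{n!^2\,V(S)\,p_0\cdots p_n}.\tag{4}$$

*Proof.* Triangulating the facets of an admissible polytope and coning from a generic interior point shows that admissible simplices generate $A_n$.

Let $S$ be admissible, so that all $p_i\ne0$. If $s=p_i+p_j\neq0$, put $m=(p_iv_i+p_jv_j)/s$, and choose $w\ne m$ close to $m$ on the line $v_iv_j$. Then $S$ is a signed sum of the two admissible simplices obtained by replacing $v_i$ or $v_j$ by $w$. In each of them the pair $p_i,p_j$ becomes $s-\delta,\delta$ with $|\delta|$ small, and the other coordinates are unchanged.

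Use this move to merge the positive coordinates. As $\sum p_i=1$, we reach simplices in which one coordinate exceeds the sum of the moduli of the negative ones. Then merge this coordinate with the negative ones in turn. In these moves $m$ lies outside the edge, and choosing $w$ beyond $m$ makes $\delta>0$. We end with simplices in $\mathcal P^n_{(o)}$.

For these simplices, (4) is a direct computation. Parametrize the line $v_iv_j$ with origin $m$, so that the edge is $[a,b]$. With the other vertices fixed, the right side of (4) is a constant multiple of $1/b-1/a$. It is therefore additive under the move, and (4) holds in general. ∎

## 3. Facet sums and the valuations $\kappa$ and $L_\ell$

We use the following standard facts about Milnor K-theory tensored with $\mathbb Q$ (see [4, Ch. 7] and [16, §11]).

- Symbols multiply by concatenation and are alternating, and $\{-1\}=0$.
- Symbols of length at least $2$ with rational entries vanish, because $K_2(\mathbb Q)$ is torsion.
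- Each $a\in\mathbb R\cup\{\infty\}$ has a residue map $K^M_m(\mathbb R(z))\otimes\mathbb Q\to\mathsf K_{m-1}$. It kills symbols of units at $a$. It sends $\{\varpi\}\xi$ to $\xi(a)$ if $\varpi$ is a uniformizer and $\xi$ is a symbol of units.
- *Reciprocity:* if the entries of a symbol have only real zeros and poles, these residues sum to $0$.

We write $\operatorname{res}_t$ for the residue at $z=1/t$.

The bracket is alternating and is unchanged by a common factor. Since $\{r,1+r\}=0$, we have, for $a_0+a_1\ne0$,
$$\langle a_0,\dots,a_m\rangle=\{a_0/a_1\}\langle a_1,\dots,a_m\rangle=\{a_0/a_1\}\langle a_0+a_1,a_2,\dots,a_m\rangle.\tag{5}$$
By induction, the bracket vanishes when $\sum a_i=0$.

Call $x$ *generic* for an admissible $P$ if the numbers $t_F$ are distinct and nonzero. Choose a linear map $\pi:\mathbb R^n\to\mathbb R^{n-1}$ with
$$\det(\pi y_1,\dots,\pi y_{n-1})=\det(x,y_1,\dots,y_{n-1}).$$
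It has kernel $\mathbb Rx$ and is unique up to $\mathrm{SL}(n-1)$. For generic $x$, each $\pi F$ is admissible. Put $\partial_FP=\pm\pi F\in A_{n-1}$, with the plus sign if the direction $x$ points out of $P$ at $F$.

In a linear relation among polytopes, the signed facets in each hyperplane cancel. Hence, for any homomorphisms $\nu_t$ on $A_{n-1}$, the *facet sum*
$$\sum_F\nu_{t_F}(\partial_FP)\tag{6}$$
respects all linear relations among polytopes for which $x$ is generic.

Let $S$ be an admissible simplex with facets $F_i$, and write $\partial_i=\partial_{F_i}$. Its barycentric coordinate functions are $p_i(1-u_{F_i}\cdot y)$. So $x\mapsto(t_0,\dots,t_n)$ is an isomorphism onto $p^\perp$, and the sign in $\partial_iS$ is $\operatorname{sgn}(p_it_i)$. The simplex $\pi F_i$ has volume $n|p_it_i|V(S)$ and orientation $(-1)^i\varepsilon\operatorname{sgn}(p_it_i)$. The barycentric coordinates of $o$ in it are $p_j(1-t_j/t_i)$. Therefore
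$$\begin{gathered}V(\partial_iS)=np_it_iV(S),\qquad V^*(\partial_iS)=\frac{n\,t_i^{n-1}V^*(S)}{\prod_{j\ne i}(t_i-t_j)},\\ \kappa(\partial_iS)=\operatorname{res}_{t_i}\xi_S,\qquad\text{where }\xi_S=\varepsilon\,\big\langle p_j(1-zt_j)\big\rangle_{j=0}^n.\end{gathered}\tag{7}$$

**Lemma 3.** *The maps in (1) extend to homomorphisms on $A_n$. For $n\ge2$ and generic $x$,*
$$\kappa(P)=-\sum_F\{t_F\}\,\kappa(\partial_FP),\qquad L_\ell P(x)=\sum_Ft_F\,\ell(\kappa(\partial_FP)).\tag{8}$$

*Proof.* For $n=1$ and $v_0<v_1$ we have $\kappa[v_0,v_1]=\{v_1\}-\{v_0\}$, which is additive. By induction on $n$ and the property of (6), it suffices to prove (8) for simplices.

The residues of $\{z\}\xi_S$ are $\kappa(S)$ at $0$, $\{t_i\}\kappa(\partial_iS)$ at $1/t_i$, and $-\varepsilon\langle p_jt_j\rangle_j=0$ at $\infty$. Reciprocity gives the first formula.

For the second, write $d\log\xi_S=dz\wedge\omega(z)+\omega'(z)$ with $\omega,\omega'\in\mathbb R(z)\otimes_{\mathbb R}\Omega^\bullet_{\mathbb R/\mathbb Q}$. We have
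$$d\log\big(p_j(1-zt_j)\big)=d\log p_j-\frac{t_j\,dz+z\,dt_j}{1-zt_j}.$$
So $\omega$ vanishes at infinity and has at most simple poles, at the points $1/t_i$. The residue at $1/t_i$ is obtained by substituting $z=1/t_i$ and $dz=d(1/t_i)$ in the remaining factors, so it equals $d\log\kappa(\partial_iS)$. Partial fractions give
$$\omega(0)=-\sum_i t_i\,d\log\kappa(\partial_iS).$$
Direct evaluation gives $\omega(0)=-\varepsilon\sum_i(-1)^it_i\,d\log\langle p_j\rangle_{j\ne i}$. Now apply $\Lambda$. ∎

By (1), $\kappa(\phi P)=\operatorname{sgn}(\det\phi)\,\kappa(P)$ for $\phi\in\mathrm{GL}(n)$, and $L_\ell$ is contravariant.

## 4. Proof of Theorem C

Lemma 3 gives the "if" part. Let $\mu$ be an invariant valuation, extended to $A_n$. We write $\oplus$ for the convex hull of bodies in complementary coordinate subspaces.

### 4.1. Reduction to cross-polytopes

Fix $B\in\mathcal P^{n-1}_{(o)}$, placed in $\{0\}\times\mathbb R^{n-1}$. For $a,b>0$ consider
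$$[B,\,b(1,y)]\cup[B,\,-a(1,y')]\in A_n.$$
By additivity, its value under $\mu$ has the form $f(b,y)+f'(a,y')$. Invariance under shears gives
$$f(b,y+w)-f(b,y)=f'(a,y')-f'(a,y'+w).$$
Both sides therefore equal an additive function $\Phi_B(w)$, and the value is $\mu([-a,b]\oplus B)+\Phi_B(y-y')$.

If $B=[w,v_2,\dots,v_n]$, then $S=[(-a,w),(b,w),v_2,\dots,v_n]$ is such a union. Hence
$$\mu(S)=\mu([-a,b]\oplus B)+\Phi_B\big((1/a+1/b)\,w\big).\tag{9}$$
Every simplex in $\mathcal P^n_{(o)}$, with any numbering of its vertices, has this form up to $\mathrm{SL}(n)$. Here $b/a=p_0/p_1$. The simplex $B$ has the same orientation as $S$ and has coordinates $(p_0+p_1,p_2,\dots,p_n)$.

**Lemma 4.** *An invariant valuation that vanishes on all cross-polytopes $\bigoplus_i[-a_i,b_i]$ is zero.*

*Proof.* This is trivial for $n=1$. By induction, $\mu$ vanishes on all $[-a,b]\oplus B$.

Let $\Psi(p;s)$ be the value of $\mu$ on a positively oriented simplex with coordinates $p>0$ and $V^*(S)=s$. By (4), in (9) we have $V^*(S)=c_B(1/a+1/b)$, with $c_B$ depending only on $B$. So $\Psi$ is additive in $s$, and it does not change when $p_0,p_1$ vary with fixed sum. The same holds for every pair of indices. Thus $\Psi(p;s)=\psi(s)$ with $\psi$ additive.

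By Lemma 2, $\mu=\psi\circ V^*$. Evaluating on cross-polytopes gives $\psi=0$. ∎

Now split $\mu$ into its even and odd parts with respect to a reflection, and treat them separately.

### 4.2. Even valuations

In $A_1$ we have $[-a,b]+[-b,a]=[-a,a]+[-b,b]$. Hence there is a function $f$ on $(0,\infty)$ with
$$\mu\Big(\bigoplus_i[-a_i,b_i]\Big)=\sum_{c_i\in(a_i,b_i)}f(c_1\cdots c_n),$$
the sum being over the $2^n$ ways to choose each $c_i$ from the pair $a_i,b_i$. For $f(h)=h$ the sum is $n!V$, and for $f(h)=1/h$ it is $V^*$. By Lemma 4 it suffices to show that $f(h)=c+\psi_1(h)+\psi_2(1/h)$ with additive $\psi_i$. Fixing the last $n-2$ summands, we may assume $n=2$.

Write $T_\lambda f(h)=f(\lambda h)$ and $E_s=T_s+T_{1-s}-1$ for $0<s<1$. Let $\mathcal N$ be the space of additive functions of $1/h$. It is invariant under all $T_\lambda$. On $\mathcal N$, the operator $T_2$ acts as $1/2$ and $E_{1/2}$ acts as $3$.

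For arbitrary $p_0,p_1,p_2>0$, apply (9) with $w=-p_2/(p_0+p_1)$, $v_2=1$, $a=hp_1$ and $b=hp_0$. The triangle $S$ has coordinates proportional to $p$ and area $h(p_0+p_1+p_2)/2$. So $\mu(S)$ is symmetric in $p$. As a function of $h$,
$$\mu(S)\equiv(T_{p_0}+T_{p_1}+T_{p_2})f+T_{p_2}E_{p_0/(p_0+p_1)}f\pmod{\mathcal N}.$$
Applying $T_{1/(p_0p_1p_2)}$ shows that the class of $T_{1/(p_0p_1)}E_{p_0/(p_0+p_1)}f$ is symmetric in $p$. It does not depend on $p_2$, so it does not depend on $p$. Thus there is a function $k$ with $T_\lambda E_sf\equiv k$ for all $\lambda$ and $s$.

In particular $T_\lambda k\equiv k$. After changing $k$ by an element of $\mathcal N$, we have $T_2k=k$. Then $T_\lambda k-k\in\mathcal N$ is fixed by $T_2$, so it is zero. Hence $k$ is constant, and $E_s(f-k)\in\mathcal N$ for all $s$.

Choose $f_2\in\mathcal N$ such that $f_1=f-k-f_2$ satisfies $E_{1/2}f_1=0$. Then $E_sf_1\in\mathcal N$ is killed by $E_{1/2}$, so it is zero. This says that $f_1$ is additive, as required.

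### 4.3. Odd valuations

Let $J$ be the augmentation ideal of the integral group ring of the multiplicative group $(0,\infty)$, with basis elements $\delta_a$. An odd $\mu$ vanishes on cross-polytopes with a symmetric summand. So
$$(\delta_{b_1}-\delta_{a_1},\dots,\delta_{b_n}-\delta_{a_n})\mapsto\mu\Big(\bigoplus_i[-a_i,b_i]\Big)$$
defines a multi-additive form on $J^n$. It is antisymmetric. By invariance under diagonal matrices, ring elements can be moved between its slots.

Write $*$ for the form in two of the slots. For $r,f,g\in J$,
$$(rf)*g=r*(fg)=(rg)*f=-f*(rg)=-(rf)*g.$$
So the form factors in each slot through $J/J^2\cong(0,\infty)$. That is,
$$\mu\Big(\bigoplus_i[-a_i,b_i]\Big)=\Theta(b_1/a_1,\dots,b_n/a_n),$$
where $\Theta$ is alternating and is a homomorphism in each entry.

By Lemma 4, $\mu(\lambda P)=\mu(P)$ for $\lambda>0$. So $\mu$ is invariant under all linear maps of positive determinant. Doubling $a$ and $b$ in (9) now shows that the last term of (9) is zero. Iterating (9) gives, for positively oriented $S$,
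$$\mu(S)=\Theta\Big(\frac{p_0}{p_1},\frac{p_0+p_1}{p_2},\dots,\frac{p_0+\dots+p_{n-1}}{p_n}\Big).$$
If $p_1=p_2$, then $S$ has a linear symmetry of determinant $-1$, so $\mu(S)=0$. Hence $\Theta(r,1+r,\dots)=0$ for all $r>0$ and arbitrary further entries.

Extend $\Theta$ to entries in $\mathbb R^\times$ by taking absolute values. Choosing $r=-a$, $a/(1-a)$ or $a-1$, whichever is positive, gives $\Theta(a,1-a,\dots)=0$. So $\Theta$ factors through $\mathsf K_n$. By (5) and Lemma 2, $\mu=\Theta\circ\kappa$. ∎

## 5. Proof of Theorem A

### 5.1. The maps in (2) are contravariant valuations

The first term is continuous in $x$. It has the form (6) for generic $x$, because $V(\partial_FP)=nt_FV_F$. The gauge terms are valuations because union and intersection correspond to the minimum and maximum of gauges. The last three terms were treated above.

To define $M_g$, let $\rho=\rho_{K,x}$ be the density of the image of Lebesgue measure on $K^*$ under $y\mapsto x\cdot y$. It is a valuation in $K$, and $\rho_{\phi K,\phi x}=\rho_{K,x}$ for $\phi\in\mathrm{SL}(n)$.

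By Brunn's theorem, $\rho^{1/(n-1)}$ is concave on its support, which has $0$ as an interior point. So $\rho$ has bounded variation on $\mathbb R$, and $\rho'$ has bounded variation on some interval $[-\delta,\delta]$. Both bounds, and $\delta$, are locally uniform in $(K,x)$.

Write $g=g_0+g_1$, with $g_0$ supported in $(-\delta,\delta)$ and $g_1\in C^1(\mathbb R)$. Set
$$M_gK(x)=\int g_0\,d\rho'-\int g_1'\,d\rho.$$
Integration by parts shows that this is independent of the splitting, and that it equals $\int g''\rho$ for smooth $g$.

If $(K,x)$ converges, then $\rho$ converges as a distribution. By the uniform bounds, $d\rho$ and $d\rho'|_{(-\delta,\delta)}$ converge weak-$*$. So $M_g$ is a contravariant valuation on $\mathcal K^n_{(o)}$ that is jointly continuous in $(K,x)$.

Write $G[t_0,\dots,t_n]$ for divided differences. For a simplex $S\in\mathcal P^n_{(o)}$ and generic $x$,
$$M_gS(x)=V^*(S)\,G[t_0,\dots,t_n]\qquad\text{if }G^{(n-2)}=n!\,g.\tag{10}$$
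For smooth $g$ this is the Hermite–Genocchi formula. The general case follows by approximating $g_0$ uniformly and $g_1$ locally in $C^1$.

### 5.2. Coning from $x$

Let $Z$ be a contravariant valuation, extended to $A_n$. For $t\ne0,1$ and admissible $B\subset\mathbb R^{n-1}$, the pyramid $[e_1,\{1/t\}\times B]$ is admissible. Define
$$\nu_t(B)=\operatorname{sgn}(1/t-1)\;Z\big([e_1,\{1/t\}\times B]\big)(e_1),\qquad\nu_1=0.$$
Each $\nu_t$ is an $\mathrm{SL}(n-1)$ invariant homomorphism on $A_{n-1}$.

Let $x$ be generic for an admissible $P$. Then $P=\sum_{t_F\ne1}\pm[x,F]$ in $A_n$, with the plus sign when the point $x$ is on the inner side of $F$. This sign is $\operatorname{sgn}(1/t_F-1)$ times the sign in $\partial_FP$.

The map $y\mapsto(u_F\cdot y/t_F,\ \pi y)$ lies in $\mathrm{SL}(n)$. It sends $x$ to $e_1$ and $F$ to $\{1/t_F\}\times\pi F$. So $ZP(x)$ equals the facet sum (6). By Theorem C in dimension $n-1$,
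$$ZP(x)=\sum_F\Big(\alpha\big(t_F,V(\partial_FP)\big)+\beta(t_F)\chi(\partial_FP)+\gamma\big(t_F,V^*(\partial_FP)\big)+\theta\big(t_F,\kappa(\partial_FP)\big)\Big),$$
where $\alpha,\gamma,\theta$ are additive in the second variable. Call the four sums $Z_\alpha,Z_\beta,Z_\gamma,Z_\theta$.

Replace $(P,x)$ by $(\phi P,\phi x)$ with $d=\det\phi$ rational. The four sums are multiplied by $|d|$, $1$, $1/|d|$ and $\operatorname{sgn}d$. Taking $d=1,2,4,-1$ expresses each of them as a fixed linear combination of the values $Z(\phi P)(\phi x)$. Hence each of them agrees, at generic $x$, with a contravariant homomorphism $A_n\to\mathcal C$.

We now identify these four valuations. By Lemma 2 it suffices to do so on simplices.

### 5.3. A regularity lemma

Call a function *tame* if it agrees, outside a finite set, with a continuous function on $\mathbb R$. De Bruijn's theorem [2] states that if $k(\cdot+h)-k$ is continuous on $\mathbb R$ for every $h$, then $k$ is the sum of a continuous and an additive function.

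**Lemma 5.** *If $k(\cdot+h)-k$ is tame for all $h$, then $k$ is the sum of a tame and an additive function. If $k\circ\sigma-k$ is tame for all affine bijections $\sigma$ of $\mathbb R$, then $k$ is tame.*

*Proof.* Let $d_h$ be the continuous version of $k(\cdot+h)-k$, and put $\tilde k(h)=d_h(0)$. Then $\tilde k(a+h)-\tilde k(a)=d_h(a)$, so de Bruijn's theorem applies to $\tilde k$.

The function $e=k-\tilde k$ differs from each of its translates at finitely many points only. Use the translations by $1$ and $\sqrt2$. They show that $e$ is constant outside a finite set on each coset of $\mathbb Z+\sqrt2\,\mathbb Z$, and constant on all but finitely many cosets. The other translations show that these constants coincide. So $e$ is tame.

Under the second hypothesis, the additive part $A$ of $k$ is tame, because $A(s)=A(2s)-A(s)$. ∎

### 5.4. The parts $Z_\alpha$ and $Z_\beta$

Put $\zeta(t,s)=\alpha(t,nts)$, so that $Z_\alpha P(x)=\sum\zeta(t_F,V_F)$ for $P\in\mathcal P^n_{(o)}$ and generic $x$. Put $f_s(a)=\zeta(a/s,s)$.

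Take a simplex with cone volumes $s,1,\dots,1$. Since $n\ge3$, for any $h$ we can fix distinct nonzero $t_2,\dots,t_n$ with sum $-h$. Let $t_0=(a+h)/s$ and $t_1=-a$. Continuity in $x$ shows that $f_s(a+h)+f_1(-a)$ is tame in $a$. Subtracting the case $s=1$, $h=0$ shows that $f_s(\cdot+h)-f_1$ is tame.

By Lemma 5 there is a single additive $A$ such that all $f_s-A$ are tame. Since $\sum t_FV_F=0$, we may subtract $A(ts)$ from $\zeta$. Then we replace each $\zeta(\cdot,s)$ by its continuous version, which is still additive in $s$. The formula for $Z_\alpha P$ now holds for a dense set of $x$, hence for all $x$.

For $P\in\mathcal P^n_{(o)}$, only the two facets meeting the line $\mathbb Rx$ contribute to $Z_\beta$. With $\eta=\beta\cdot\operatorname{sgn}$,
$$Z_\beta P(x)=\eta(\max t_F)+\eta(\min t_F)=\eta(\|x\|_P)+\eta(-\|{-x}\|_P).$$
On a simplex we can vary the largest or the smallest $t_i$ and compensate with an intermediate one. So $\eta$ is continuous on $\mathbb R^\times$, and the formula holds for all $x$.

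### 5.5. The part $Z_\gamma$

For distinct nonzero $t_0,\dots,t_n$ put
$$D(t_0,\dots,t_n;s)=\sum_i\gamma\Big(t_i,\frac{n\,t_i^{n-1}s}{\prod_{j\ne i}(t_i-t_j)}\Big).$$
By (7), $Z_\gamma S(x)=D(t;V^*(S))$ for every admissible simplex. This gives the following property.

> **(P)** If all $p_i\ne0$ and $\sum p_i\neq0$, then the restriction of $D(\cdot\,;s)$ to $p^\perp$ extends continuously to $p^\perp\setminus\{0\}$.

Consider a line on which $t_0$ and $t_1$ both move, while $t_2,\dots,t_n$ are fixed, distinct and nonzero. Since $n\ge3$, every such line lies in a hyperplane $p^\perp$ as in (P).

**Step 1: $D(t;s)=s\,G[t]+\psi(s)$.** We suppress $t_2,\dots,t_n$, and let $t'=(1-\lambda)t_0+\lambda t_1$ be a further nonzero node. The recursion for divided differences and the additivity of $\gamma$ give
$$D(t_0,t_1;s)=D(t_0,t';\lambda s)+D(t',t_1;(1-\lambda)s).\tag{11}$$
For rational $\lambda$ this reads
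$$D(t_0,t_1;s)=\lambda D(t_0,t';s)+(1-\lambda)D(t',t_1;s).\tag{12}$$
Move $(t_0,t',t_1)$ along a line on which all three coordinates and $\lambda$ are non-constant. Then $\lambda$ is rational on a dense set, so (P) gives (12) for all real $\lambda$.

Fix distinct nonzero $a_1,\dots,a_n$. Define $G_s(a_j)=0$, and $G_s(t)=D(t,a_1,\dots,a_n;s)\prod_j(t-a_j)$ for other $t\ne0$. Then $D(t;s)-G_s[t]$ is symmetric, satisfies (12), and vanishes on tuples containing all the $a_j$.

A tuple that misses some $a_j$ has two entries outside $\{a_1,\dots,a_n\}$. Apply (12) to these two entries with $t'=a_j$. Induction on the number of missing $a_j$ gives $D(t;s)=G_s[t]$.

Put $G=G_1$, and $e=G_\lambda-\lambda G$ for $\lambda\ne0,1$. Comparing (11) and (12) for $s=1$ gives $e[t_0,t',t_1,t_2,\dots,t_n]=0$. Since $t_2$ is free, $e$ is a polynomial of degree at most $n$. So $\psi(\lambda)=D(t;\lambda)-\lambda G[t]$ does not depend on $t$, and it is additive.

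**Step 2: $G$ is continuous.** Put $k(a)=G[a,t_2,\dots,t_n]$. Then $k(t_0)-k(t_1)=(t_0-t_1)G[t]$. By (P) and Lemma 5, $k$ is tame, and hence so is $G$. Replace $G$ by its continuous version. By density, $G[t]$ agrees with the extension in (P) whenever the $t_i$ are distinct.

**Step 3: $G\in C^{n-1}(\mathbb R^\times)\cap C^{n-2}(\mathbb R)$.** We use the following criterion. Suppose that for each $a$ in an open set, $G[t_0,\dots,t_m]$ has a limit as distinct nodes tend to $a$. Then $G[a,a+h,\dots,a+mh]$ converges locally uniformly as $h\to0$. Its distributional limit is $G^{(m)}/m!$, so $G$ is $C^m$ on that set.

Let distinct nodes $t_0,\dots,t_m$ tend to $a$. Let $N$ be the polynomial of degree at most $m$ that interpolates $G$ at these nodes, and put $w(y)=\prod_{i\le m}(y-t_i)$. It suffices to show that $N$ converges. We use the identity
$$G[t_0,\dots,t_n]=\big((G-N)/w\big)[t_{m+1},\dots,t_n].$$

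First let $m=n-1$ and $a\ne0$. For any $b\ne0,a$ we can let $t_n\to b$ within a fixed hyperplane as in (P). So $N(t_n)$ converges. Using $n$ different values of $b$ shows that $N$ converges.

Next let $m=n-2$ and $a=0$. For any distinct nonzero $b,b'$ we can let $(t_{n-1},t_n)\to(b,b')$ within a fixed hyperplane as in (P). So $(N/w)(t_{n-1})-(N/w)(t_n)$ converges. The limiting functionals
$$N\mapsto N(b)/b^{n-1}-N(b')/b'^{\,n-1}$$
separate the polynomials of degree at most $n-2$. So $N$ converges here too.

Thus $g=G^{(n-2)}/n!$ lies in $\mathcal G$. By (10), $Z_\gamma=M_g+\psi\circ V^*$.

### 5.6. The part $Z_\theta$

Put $T(\Xi)=\sum_{t\ne0}\theta(t,\operatorname{res}_t\Xi)$, so that $Z_\theta S(x)=T(\xi_S)$ by (7).

**Step 1: consequences of continuity.** Let $X_m$ be the group generated by the elements
$$\xi=\langle q_j(1-z\tau_j)\rangle_{j=0}^m,\qquad q_j\ne0,\quad\sum q_j\ne0,\quad\sum q_j\tau_j=0,$$
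with distinct nonzero *nodes* $\tau_j$. The generators of $X_n$ are the elements $\pm\xi_S$.

Let $\xi$ be a generator of $X_m$, and let $\tau=\tau_j$ be one of its nodes. Let $s\ne s'$ be nonzero numbers that are not nodes. Write $q_j(1-z\tau)=p(1-zs)+p'(1-zs')$. By (5),
$$\Big\{\frac{(s'-\tau)(1-zs)}{(s-\tau)(1-zs')}\Big\}\,\xi\tag{13}$$
is, up to sign, a generator of $X_{m+1}$.

Subtracting (13) for two different nodes gives $\{r\}\xi\in X_{m+1}$, where $r$ is a cross-ratio. Every $r\ne0,1$ arises in this way, with $s,s'$ outside any given finite set. The generators of $X_1$ are
$$f_{t,t'}=\Big\{\frac{z-1/t}{z-1/t'}\Big\}.$$
So $f_{t,t'}\,c\in X_m$ for every symbol $c\in\mathsf K_{m-1}$. Moreover, the nodes other than $t,t'$ in its representation can be chosen to avoid any given point.

Replacing $z$ by $\lambda z$ in $\xi_S$ amounts to replacing $x$ by $\lambda x$. Applying this to $f_{t,t'}c\in X_n$ gives:

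> **(a)** For $c\in\mathsf K_{n-1}$, the function $\lambda\mapsto\theta(\lambda t,c)-\theta(\lambda t',c)$ is continuous on $\mathbb R^\times$.

Next let $\xi$ be a generator of $X_{n-1}$, and put $k(s)=T(\{1-zs\}\xi)$. In (13) take $s'=\tau+r(s-\tau)$ with $r\ne0,1$ fixed. Then $p,p'$ are fixed. So, up to sign and an additive constant, $k(s)-k(s')$ equals $Z_\theta S(x)$, where $S$ is fixed and $x$ moves on a line missing $o$.

Hence $k\circ\sigma-k$ is tame for every dilation $\sigma$ about a node. These dilations generate the affine group, so $k$ is tame by Lemma 5. If $s$ is neither $0$ nor a node, we can choose $r$ so that $s'$ is not exceptional, and then $k$ is continuous at $s$. Applying this to $f_{t_1,t_2}c\in X_{n-1}$ and computing the three residues gives:

> **(b)** For a symbol $c\in\mathsf K_{n-2}$ put $e(t,s)=\theta(s,\{1-s/t\}c)-\theta(t,\{1-s/t\}c)$. Then $e(t_1,s)-e(t_2,s)$ is continuous in $s\ne0,t_1,t_2$.

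**Step 2: continuous solutions of (b).** *If $\theta$ satisfies (b) and is continuous in its first variable, then $\theta(t,\cdot)=t\ell+\ell_0$ with $\ell$ differential.*

Write $\vartheta(t,a)=\theta(t,\{a\}c)$, and put $s=(1-\lambda)t_1+\lambda t_2$ in (b). After discarding continuous terms, we find that
$$C=\vartheta(s,\lambda)-\vartheta(t_1,\lambda)-\vartheta(s,1-\lambda)+\vartheta(t_2,1-\lambda)$$
is continuous in $\lambda$ wherever $\lambda\neq0,1$ and $s\ne0$.

Suppose that $\vartheta(\cdot,q)$ is affine for all rational $q$. Then $C/(t_2-t_1)$ is independent of $(t_1,t_2)$ for rational $\lambda$, and hence for all $\lambda$. For fixed $\lambda$ this is a Pexider equation
$$\varphi(s)=\varphi_1(t_1)+\varphi_2(t_2)$$
in continuous functions on $\mathbb R^\times$, where $\varphi_1-\vartheta(\cdot,\lambda)$ is linear. So $\varphi$ is affine on each half-line. Taking $|t_2|$ large shows that $\vartheta(\cdot,\lambda)$ is affine on all of $\mathbb R^\times$.

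Since $n-1\ge2$, rational symbols in $\mathsf K_{n-1}$ vanish. Induction on the number of irrational entries of a symbol now gives $\theta(t,\cdot)=t\ell+\ell_0$ with additive $\ell,\ell_0$.

For positive probability vectors put $H_c(\lambda_1,\dots,\lambda_k)=\sum\lambda_i\,\ell(\{\lambda_i\}c)$. These functions are symmetric and satisfy
$$H_c(r\lambda_1,(1-r)\lambda_1,\lambda_2,\dots)=H_c(\lambda_1,\lambda_2,\dots)+\lambda_1H_c(r,1-r).$$
Also $H_c(\lambda,1-\lambda)=C/(t_2-t_1)$ is continuous on $(0,1)$. By Lee's theorem [9], these three properties imply that $H_c$ is a multiple of Shannon entropy.

If $c\ne0$, write $c=\pm\{a\}c'$ with $0<a<1$. Then $H_c(a,1-a)=0$, because $\{a,a\}=\{1-a,a\}=0$. So $H_c=0$. This says that $a\mapsto a\,\ell(\{a\}c)$ is additive, hence a derivation. Thus $\ell$ is differential.

**Step 3: the general case.** By (a) and (b), Step 2 applies to $\theta(\lambda t,\cdot)-\theta(t,\cdot)$ for each $\lambda\in\mathbb R^\times$. So
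$$\theta(\lambda t,\cdot)-\theta(t,\cdot)=t\ell_\lambda+\theta_0(\lambda,\cdot).$$
Composing two dilations shows that $\ell_\lambda=(\lambda-1)\ell$ with $\ell=\ell_2$, and that $\theta_0$ is a homomorphism in $\lambda$. Hence $\theta(t,\cdot)$ equals $t\ell+\theta_0(t,\cdot)$ plus a term independent of $t$.

That last term contributes nothing to $Z_\theta$, by reciprocity for $\xi_S$. The term $t\ell$ contributes $L_\ell$, by (8). So Step 1 applies to $\theta_0$, and (b) says that
$$R_c(s/t_1)-R_c(s/t_2),\qquad\text{where } R_c(s)=\theta_0(s,\{1-s\}c),$$
is continuous in $s\ne0,t_1,t_2$. We claim that $R_c=0$.

Suppose first that $R_c$ vanishes on the rationals. By continuity, $R_c(qs)=R_c(s)$ for rational $q$. For real $a$, the continuous function $R_c(as)-R_c(s)$ is then invariant under rational dilations, so it is constant. Hence $R_c$ is the restriction of a homomorphism $\mathbb R^\times\to\mathbb R$. It follows that
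$$\theta_0(s,\{s\}c)=R_c(s)+R_c(1/s)=0.$$
So $\theta_0(a,\{b\}c)$ is antisymmetric in $a,b$. This gives $R_c(s)+R_c(1-s)=0$. The numbers $s(1-s)$ generate $\mathbb R^\times$, so $R_c=0$.

We verify the supposition by induction on the number of irrational entries of $c$. If there are none, then $\{1-q\}c=0$ for rational $q$. Otherwise let $c=\{a\}c'$ with $a$ irrational. The antisymmetry, already known for $\{1-q\}c'$, gives
$$R_c(q)=-\theta_0(q,\{a,1-q\}c')=\theta_0(a,\{q,1-q\}c')=0.$$

This proves the claim, which is the remaining defining relation of $\mathsf K_n$. Therefore $\theta_0(t,c)=-\Theta(\{t\}c)$ for an additive $\Theta:\mathsf K_n\to\mathbb R$. By (8), $Z_\theta=L_\ell+\Theta\circ\kappa$. Theorem A follows. ∎

## 6. Measurable valuations and consequences

**Proof of Theorem B.** The right side of (3) is jointly continuous in $(K,x)$, by §5.1 and the weak continuity of cone-volume measures. It is a contravariant valuation on $\mathcal K^n_{(o)}$; for the first term see [10, Theorem 4.1]. Since polytopes are dense, it remains to prove uniqueness and to treat measurable $Z$ on $\mathcal P^n_{(o)}$.

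*Uniqueness.* By §5.2 the three parts can be considered separately.

Suppose that $\sum\zeta(t_F,V_F)$ vanishes identically, with $\zeta$ as in Theorem A. In the notation of §5.4, $\sum_{i=0}^n f_{s_i}(a_i)=0$ whenever $s_i>0$ and $\sum a_i=0$. Taking all $a_i=0$ gives $\zeta(0,\cdot)=0$. Then all $f_s$ coincide and are additive, so $\zeta(t,s)=cts$.

If the gauge terms vanish, then $\eta(a)+\eta(-b)=0$ for all $a,b>0$. If $M_g=0$, then (10) shows that $G$ is a polynomial of degree less than $n$, so $g$ is affine.

*Representation.* If $Z$ is measurable, then so are its four parts, by §5.2. For $Z_\gamma$ this makes $\psi$ linear, and we absorb it by adding a quadratic to $g$.

The terms $\Theta\circ\kappa$ and $L_\ell$ are the even and odd parts of $Z_\theta$ in $x$, so both are measurable. By (1), $\Theta\{a_1,\dots,a_n\}$ is measurable in each entry. So is $\ell\{a_1,\dots,a_{n-1}\}$: take $u_{F_i}=e_i$ for $i\ge1$, $p_0=p_1$ and $x=e_1$. Each is therefore a multiple of $\prod\log|a_i|$. Both are alternating in at least two entries, so $\Theta=0$ and $\ell=0$.

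For $Z_\alpha$, apply linear maps of determinant $\lambda>0$ that fix $x$. This shows that $\sum\zeta(t_F,\lambda V_F)$ is measurable in $\lambda$, hence linear. By uniqueness,
$$\zeta(t,\lambda)=\lambda\zeta(t,1)+t\,c(\lambda)$$
with $c$ additive. Hence $\sum t_F\,c(V_F)$ is measurable. For a box $[-1,b]\times B$ with $V(B)=n$ and $x=e_1$, this sum equals $c(b)/b-c(1)$. So $c$ is linear, and $Z$ has the form (3). ∎

**Li's theorem.** Let $Z:\mathcal K^n_o\to C(\mathbb R^n)$ be a continuous contravariant valuation. Under $(K,x)\mapsto(\lambda K,\lambda x)$, the three parts of (3) scale by $\lambda^n$, $1$ and $\lambda^{-n}$. As $\lambda\to0$, their sum tends to $Z\{o\}(o)$. So $M_g=0$ and the gauge part is constant.

Letting $t\to\infty$ in the boxes $[-1/t,1]\times B$ gives $\zeta(t)=c|t|+c't+o(|t|)$ as $|t|\to\infty$. This is the representation in [10, Theorem 1.1].

Finally, we remove the homogeneity assumption from the contravariant classification in [14].

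**Corollary D.** *Let $n\ge3$. A map $\Phi$ from $\mathcal P^n_{(o)}$ to convex bodies is a measurable valuation for Minkowski addition, with $\Phi(\phi P)=\phi^{-t}\Phi P$ for all $\phi\in\mathrm{SL}(n)$, if and only if*
$$h_{\Phi P}(x)=c_1h_{\Pi P}(x)+c_2h_{P^*}(x)+c_3h_{-P^*}(x)+\int_{P^*}\big(c_4|x\cdot y|+c_5\,x\cdot y\big)\,dy$$
*with $c_1,\dots,c_4\ge0$ and $c_5\in\mathbb R$. Here $\Pi P$ is the projection body.*

*Proof.* The "if" part is clear. Conversely, apply Theorem B to $h_{\Phi P}$, which is $1$-homogeneous in $x$. By uniqueness, for every $\lambda>0$:

- $\zeta(\lambda t)-\lambda\zeta(t)$ is linear;
- $\eta(\lambda t)-\lambda\eta(t)$ is a multiple of $\operatorname{sgn}t$;
- $g''(\lambda t)=\lambda g''(t)$ as distributions.

This gives the stated formula with real coefficients, plus a possible term coming from $\zeta(t)=b\,t\log|t|$. All other terms are Lipschitz in $x$, and this one is not when $P$ is a simplex and $b\neq0$. So $b=0$.

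For a simplex, the integral is $C^1$ away from $o$. Each of the first three support functions has a kink at some point where the other two are smooth. Convexity therefore forces $c_1,c_2,c_3\ge0$. Replacing $P$ by $\lambda P$ and letting $\lambda\to0$ makes the integral dominant, so $c_4\ge0$. ∎

## References

1. N. Arkani-Hamed, Y. Bai, T. Lam, Positive geometries and canonical forms, *J. High Energy Phys.* (2017), no. 11, 039.
2. N. G. de Bruijn, Functions whose differences belong to a given class, *Nieuw Arch. Wiskunde* 23 (1951).
3. P. Filliman, The volume of duals and sections of polytopes, *Mathematika* 39 (1992).
4. P. Gille, T. Szamuely, *Central Simple Algebras and Galois Cohomology*, Cambridge University Press, 2006.
5. C. Haberl, M. Ludwig, A characterization of $L_p$ intersection bodies, *Int. Math. Res. Not.* (2006), 10548.
6. C. Haberl, L. Parapatits, The centro-affine Hadwiger theorem, *J. Amer. Math. Soc.* 27 (2014).
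7. C. Haberl, L. Parapatits, Moments and valuations, *Amer. J. Math.* 138 (2016).
8. C. Haberl, L. Parapatits, Centro-affine tensor valuations, *Adv. Math.* 316 (2017).
9. P. M. Lee, On the axioms of information theory, *Ann. Math. Statist.* 35 (1964).
10. J. Li, Affine function valued valuations, *Int. Math. Res. Not.* (2020); arXiv:1802.04737.
11. J. Li, SL(n) covariant function-valued valuations, *Adv. Math.* 377 (2021); arXiv:2112.10579.
12. M. Ludwig, Valuations on polytopes containing the origin in their interiors, *Adv. Math.* 170 (2002).
13. M. Ludwig, Intersection bodies and valuations, *Amer. J. Math.* 128 (2006).
14. M. Ludwig, Minkowski areas and valuations, *J. Differential Geom.* 86 (2010).
15. M. Ludwig, Geometric valuation theory, *European Congress of Mathematics*, EMS Press, 2023; arXiv:2111.09024.
16. J. Milnor, *Introduction to Algebraic K-Theory*, Princeton University Press, 1971.
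17. A. A. Suslin, Homology of $GL_n$, characteristic classes and Milnor K-theory, *Lecture Notes in Math.* 1046, Springer, 1984.
18. Z. Tang, J. Li, G. Leng, SL(n) contravariant function-valued valuations on polytopes, arXiv:2403.12890.
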